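\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{enumerate}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{qst}{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\ord}{ord}

\title{On Griess algebras of simple vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Griess algebra of a vertex operator algebra $V=\C\one\oplus V_2\oplus V_3\oplus\cdots$ is the commutative nonassociative algebra carried by $V_2$. If $V$ is simple then this algebra is finite-dimensional and has an identity and a non-degenerate Frobenius form. Some families of algebras with these properties are known to be Griess algebras, and Roitman embedded every such algebra into the weight two part of a graded vertex algebra.

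We prove that there are no further restrictions: every finite-dimensional commutative complex algebra with an identity and a non-degenerate Frobenius form is the whole Griess algebra of a simple vertex operator algebra. In particular, this holds for the exceptional Jordan algebra and for all simple Matsuo algebras of finite 3-transposition groups with non-degenerate form.
\end{abstract}

{\bf keywords:} Griess algebra, vertex operator algebra, Frobenius form, Albert algebra, Matsuo algebra

\section{Introduction}

The algebra that Griess used to construct the Monster reappears as the weight two part of the moonshine module of Frenkel, Lepowsky, and Meurman \cite{FLM}. A similar commutative algebra is present in many other vertex operator algebras. Miyamoto's study of its idempotents \cite{Miy} led to Majorana algebras and later to axial algebras \cite{HRS}. These theories keep the commutative algebra and forget the vertex operator algebra. In this paper we ask which commutative algebras can be obtained in this way.

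All algebras are over $\C$. Recall that the weight spaces of a vertex operator algebra $V=\bigoplus V_k$ are finite-dimensional by definition. We say that $V$ is of {\it moonshine type} if $V_0=\C\one$ and $V_k=0$ for $k<0$ and $k=1$. The formulas $ab=a_{(1)}b$ and $(a,b)\one=a_{(3)}b$ then define a commutative product and a symmetric bilinear form on $V_2$. The form is {\it Frobenius}, that is, $(ab,c)=(a,bc)$. The space $V_2$ with this structure is the {\it Griess algebra} of $V$. Half of the conformal vector is its identity, and the form is non-degenerate if $V$ is simple \cite{FLM,Li}.

The converse problem has been solved for particular families. Lam realized commutative associative algebras \cite{Lam96} and special Jordan algebras of matrices \cite{Lam99}. Ashihara and Miyamoto \cite{AM} realized the Jordan algebra of symmetric matrices with an arbitrary central charge, and Ashihara \cite{As} considered spin factors. Some Matsuo algebras come from lattices \cite{DLMN,Mat}. The constructions for Jordan algebras do not cover the exceptional 27-dimensional Albert algebra, and to our knowledge its case has been open. The closest general result is due to Roitman \cite{R08}. For every commutative algebra $A$ with a non-degenerate Frobenius form he constructed a simple graded vertex algebra with $V_0=\C\one$, $V_1=0$, and $A\subseteq V_2$. His theorem asserts neither that $V_2=A$ nor that the weight spaces are finite-dimensional. We obtain both properties.

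\begin{theorem}\label{thm:1}
Suppose that $A\neq0$ is a finite-dimensional commutative algebra with an identity $e$ and a non-degenerate Frobenius form. Then there is a simple vertex operator algebra $V$ of moonshine type whose Griess algebra is isomorphic to $A$ together with its form. The conformal vector of $V$ is $2e$, the central charge is $8(e,e)$, and $V$ can be chosen to be generated by $V_2$.
\end{theorem}

Thus the obvious necessary conditions characterize the Griess algebras of simple vertex operator algebras of moonshine type. We record some special cases.

\begin{theorem}\label{thm:2}
The following statements hold.
\begin{enumerate}[(i)]
\item Every finite-dimensional simple Jordan algebra, including the Albert algebra, is the Griess algebra of a simple vertex operator algebra of moonshine type with any prescribed non-zero central charge.
\item The same is true for the Matsuo algebra $M_\eta(G,D)$ of a finite connected 3-transposition group, provided that $-2/\eta$ is not an eigenvalue of the non-commuting graph on $D$.
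\item Every finite-dimensional commutative algebra is a subalgebra of the Griess algebra of a simple vertex operator algebra of moonshine type.
\end{enumerate}
\end{theorem}

Our plan resembles the description of 3-generated axial algebras of Jordan type by Gorshkov and Staroletov \cite{GS}. They regard the values of the Frobenius form on products of generators as parameters and reduce all products to a finite spanning set with coefficients depending on these parameters. They find constraints by evaluating one value of the form in two ways, show that for $\eta=1/2$ the parameters are free, and study ideals through the radical of the form. We take similar steps for a universal vertex algebra, with a finite spanning set in each weight. There are now infinitely many parameters. The evaluation in two ways is Lemma~\ref{l:twoways}, and a vanishing theorem on the moduli space of pointed rational curves shows that it accounts for all constraints.

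Two ideas come from elsewhere. Building a vertex algebra from its correlation functions is the method of \cite{GG,R08}. Extending a bilinear form without increasing its rank is modelled on the flat extensions of moment matrices of Curto and Fialkow \cite{CF}.

\begin{rem}
The algebra $V$ is not canonical, and our bounds for $\dim V_k$ are enormous. We do not claim that $V$ is unitary or rational, that its Virasoro subalgebras are simple, or that automorphisms of $A$ extend to $V$.
\end{rem}

\begin{qst}
Which real algebras with a positive definite Frobenius form are Griess algebras of unitary vertex operator algebras? Is the Euclidean Albert algebra one of them?
\end{qst}

In Section~\ref{sec:2} we introduce covariant functions, prove the vanishing statement, and define the universal vertex algebra. Section~\ref{sec:3} contains the proof of Theorem~\ref{thm:1}, and in Section~\ref{sec:4} we deduce Theorem~\ref{thm:2}.

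\section{Preliminaries}\label{sec:2}

\subsection{Covariant functions}\label{ss:cov}

\begin{defi}
A rational function $F(z_1,\dots,z_r)$ with poles only on the diagonals $z_i=z_j$ is covariant of weights $h_1,\dots,h_r\in\mathbb{Z}$ if
$F(\gamma z_1,\dots,\gamma z_r)\prod_i\gamma'(z_i)^{h_i}=F(z_1,\dots,z_r)$
for every M\"obius transformation $\gamma$.
\end{defi}

For $S\subseteq\{1,\dots,r\}$ let $S'$ be the complement, let $z_S=(z_i)_{i\in S}$, and put
$$h_S=\sum_{i\in S}h_i,\qquad \partial_S=\sum_{i\in S}\partial_i,\qquad K_S=\sum_{i\in S}(z_i^2\partial_i+2h_iz_i).$$
Covariance means that $F$ is homogeneous of degree $-\sum h_i$ and is annihilated by $\partial_S+\partial_{S'}$ and $K_S+K_{S'}$.

Expand $F$ in the domain where the variables $z_S$ are much smaller than the variables $z_{S'}$. We write the result as $F=\sum_kF^S_k$, where $F^S_k$ is homogeneous of degree $k-h_S$ in $z_S$. The least $k$ with $F_k^S\neq0$ is denoted by $\ord_SF$. Comparing degrees, we get
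\begin{equation}\label{eq:sl2}
\partial_SF^S_k+\partial_{S'}F^S_{k-1}=0,\qquad K_{S'}F^S_k+K_SF^S_{k-1}=0.
\end{equation}
The {\it inversion} $\iota F=\prod_i(-z_i^{-2})^{h_i}F(1/z_1,\dots,1/z_r)$ fixes $F$ and maps $F^S_k$ to $F^{S'}_k$. Hence $\ord_SF=\ord_{S'}F$. Note also that $\ord_{\{i\}}F\geq h_i$.

One point can be moved to infinity. Namely, the map $F\mapsto\lim_{z_0\to\infty}z_0^{2k}F$ identifies the covariant functions of weights $k,h_1,\dots,h_r$ with the translation invariant functions of $z_1,\dots,z_r$ that have poles only on the diagonals and are homogeneous of degree $k-\sum h_i$. It preserves $\ord_T$ for proper subsets $T$ of $\{1,\dots,r\}$.

A {\it channel} is an unordered partition $\{S,S'\}$ with $|S|,|S'|\geq2$. We denote it by either of its parts.

\subsection{A vanishing statement}

Let $r\geq4$ and let $\Mbar_{0,r}$ be the moduli space of stable rational curves with $r$ marked points. It is smooth and projective. Its boundary $\Delta=\sum\Delta_S$ is a simple normal crossing divisor whose components are indexed by the channels. Denote by $\psi_i$ the class of the cotangent line at the $i$-th point. We use the following standard facts, see \cite{ACG,KM}.
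\begin{enumerate}[(a)]
\item The canonical class is $K=\sum\psi_i-2\Delta$, and the classes $\psi_i$ are nef. The class $\kappa=\sum\psi_i-\Delta$ is ample, and $\kappa=\sum_S\frac{(|S|-1)(|S'|-1)}{r-1}\Delta_S$.
\item We have $\Delta_S\cong\Mbar_{0,S\cup\{*\}}\times\Mbar_{0,S'\cup\{*\}}$, and $-\Delta_S$ restricts to the sum of the two classes $\psi_*$. The other boundary components meeting $\Delta_S$ restrict to the boundary components of the two factors.
\item For $T\subseteq\{1,\dots,r\}$ with $|T|\geq2$ put $N_T=\sum_{i\in T}\psi_i-\sum\Delta_S$, where the second sum is over the channels both of whose parts meet $T$. Then $N_T$ is nef. Indeed, it is zero if $|T|=2$, and otherwise it is the pullback of $\kappa$ from $\Mbar_{0,T}$.
\end{enumerate}

Fix the weights $h_i$. For a vector of integers $m=(m_S)$ indexed by the channels, consider the line bundle
$$\cL(m)=\sum_ih_i\psi_i-\sum_S(m_S+1)\Delta_S .$$
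A covariant function $F$ defines a rational section $F\prod dz_i^{h_i}$ of $\sum h_i\psi_i$. Near a general point of $\Delta_S$ substitute $z_i=qx_i$ for $i\in S$. Then $q=0$ is a local equation of $\Delta_S$, and the $dx_i$ ($i\in S$) and $dz_j$ ($j\in S'$) generate the cotangent lines. So the section vanishes along $\Delta_S$ to order $\ord_SF$. Therefore, $H^0(\cL(m))$ is the space of covariant functions with $\ord_SF>m_S$ for all channels $S$.

\begin{lem}\label{l:lift}
Let $m^+$ be obtained from $m$ by increasing one coordinate $m_S$ to $k=m_S+1$, and assume that $H^1(\cL(m^+))=0$. Let $E$ be a rational function with poles only on the diagonals within $S$, on the diagonals within $S'$, and at $z_j=0$ for $j\in S'$. Suppose that
\begin{enumerate}[(i)]
\item $E$ is homogeneous of degree $k-h_S$ in $z_S$ and of degree $-k-h_{S'}$ in $z_{S'}$, and $\partial_SE=K_{S'}E=0$;
\item $\ord_TE>m_T$ for all channels $T\subsetneq S$, and $\ord_T\iota E>m_T$ for all channels $T\subsetneq S'$.
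\end{enumerate}
Then $E=F^S_k$ for some $F\in H^0(\cL(m))$.
\end{lem}
\begin{proof}
By (b), the restriction of $\cL(m)$ to $\Delta_S$ is the external product of two bundles of the same kind, with weight $k$ at the points $*$. Place $*$ at infinity in the first factor and, after inversion, in the second. Then the sections of this restriction are exactly the functions $E$ in the statement, and the restriction map is $F\mapsto F^S_k$. It is surjective because its kernel sheaf is $\cL(m^+)$.
\end{proof}

\begin{defi}
A scale is a sequence $(D_k)_{k\in\mathbb{Z}}$ of non-negative integers or symbols $\infty$ such that $D_k=0$ for $k\leq1$, $D_2=1$, and $D_{k+1}\geq10^5D_k$ for $k\geq2$.
\end{defi}

Fix a scale. Suppose that the $i$-th point has a weight $h_i\geq2$ and an integer {\it degree} $d_i$ with $1\leq d_i\leq D_{h_i}$. Put $d_S=\sum_{i\in S}d_i$. For a channel $S$ let
\begin{equation}\label{eq:kS}
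k(S)=\max\{k\mid D_k<d_S\text{ and }D_k<d_{S'}\}.
\end{equation}
Note that $k(S)\geq2$.

\begin{lem}\label{l:vanish}
There is a sequence of vectors that starts with $(1,\dots,1)$ and ends with $(k(S))$ such that each vector $m$ after the first is obtained from the previous one by increasing one coordinate by one, and satisfies $H^1(\cL(m))=0$.
\end{lem}
\begin{proof}
First, we claim that $\kappa-\sum c_S\Delta_S$ is nef whenever $0\leq c_S\leq\frac13$. By (a), this class is a non-negative combination of the $\Delta_S$. So it is non-negative on irreducible curves not contained in the boundary. By (b), its restriction to $\Delta_S$ is a sum of two classes of the same kind and of non-negative multiples of the classes $\psi_*$. The claim follows by induction on $r$.

Replacing the infinite terms of the scale by sufficiently large integers, we may assume that all $D_k$ are finite. Let $\theta$ be the piecewise linear function on $[0,\infty)$ with nodes $\theta(\log D_k)=k-1$, $k\geq2$. Then $\theta(0)=1$ and $0<\theta'\leq\frac1{11}$. For a non-empty proper subset $S$ put $\mu_S=\min(d_S,d_{S'})$ and $\varphi(S)=\theta(\log\mu_S)$. We have
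$$\varphi(\{i\})\leq h_i-1,\qquad k(S)-1<\varphi(S)\leq k(S)\ \text{ for every channel }S.$$
We show that the class $H=\sum(h_i-1)\psi_i-\sum\varphi(S)\Delta_S$ is ample.

For $t\geq0$ put $p_t(d)=1-\exp(-de^{-t})$. Choose a random subset of $\{1,\dots,r\}$ by including each $i$ independently with probability $p_t(d_i)$. It meets both $S$ and $S'$ with probability $p_t(d_S)p_t(d_{S'})$. For $|T|\geq2$ let $w_T\geq0$ be the integral, against $\theta'(t)\,dt$, of the probability that the subset equals $T$. Then
$$\sum_Tw_TN_T=\sum_ig(\{i\})\psi_i-\sum_Sg(S)\Delta_S,\qquad g(S)=\int_0^\infty p_t(d_S)p_t(d_{S'})\theta'(t)\,dt .$$
The product $p_t(d_S)p_t(d_{S'})$ lies in $[0,1]$. It is at most $\mu_Se^{-t}$ and at least $1-2e^t/\mu_S$. Use the first bound for $t\geq\log\mu_S$ and the second for $t\leq\log\mu_S$. This gives
$$-\tfrac2{11}\leq g(S)-(\varphi(S)-1)\leq\tfrac1{11}.$$
Consequently,
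$$H=\tfrac{10}{11}\kappa-\sum_Sc_S\Delta_S+\sum_Tw_TN_T+\sum_ia_i\psi_i,$$
where $c_S=\varphi(S)-\frac{10}{11}-g(S)\in[0,\frac3{11}]$ and $a_i=h_i-1-\frac{10}{11}-g(\{i\})\geq0$. By the claim, $\frac9{11}\kappa-\sum c_S\Delta_S$ is nef. So $H-\frac1{11}\kappa$ is nef and $H$ is ample.

Ampleness is an open condition. Hence we can replace the numbers $\varphi(S)$ by slightly smaller rational numbers $f(S)$ so that the class remains ample and $\lfloor f(S)\rfloor=k(S)-1$. We choose them so that no two of the numbers $\tau f(S)$ are integers for the same $\tau\in(0,1]$. Put $m_S(\tau)=1+\lfloor\tau f(S)\rfloor$. As $\tau$ grows from $0$ to $1$, these vectors form a sequence of the required shape.

For rational $\tau\in(0,1]$ the class $H_\tau=\sum(h_i-1)\psi_i-\tau\sum f(S)\Delta_S$ is ample, because the $\psi_i$ are nef. Moreover,
$$\cL(m(\tau))=K+H_\tau+\sum_S\big(\tau f(S)-\lfloor\tau f(S)\rfloor\big)\Delta_S .$$
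The Kawamata--Viehweg theorem \cite[Theorem~9.1.18]{Laz} states that a line bundle on a smooth projective complex variety has no higher cohomology if it is the sum of $K$, an ample $\mathbb{Q}$-divisor, and a simple normal crossing divisor with coefficients in $[0,1)$. Thus $H^1(\cL(m(\tau)))=0$.
\end{proof}

\subsection{The universal vertex algebra}

From now on $A$ is as in Theorem~\ref{thm:1}. Put $\omega=2e$ and $c=2(\omega,\omega)$. Let $X_2$ be a basis of a complement to $\C\omega$ in $A$.

An {\it alphabet} is a finite set $X\supseteq X_2$ of {\it letters}. Each letter $x$ has a weight $h(x)\geq2$ and a degree $\deg x\geq1$. The letters of weight two are the elements of $X_2$, and they have degree one. We put $(\omega,x)=0$ for $x\notin X_2$.

For each letter consider symbols $x(p)$, $p\in\mathbb{Z}$, and the series $x(z)=\sum_px(p)z^{-p-h(x)}$. Let $U^0$ be the module generated over these symbols by a vector $\one$, subject to the relations
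\begin{equation}\label{eq:loc}
(z-w)^{h(x)+h(y)}[x(z),y(w)]=0,\qquad x(p)\one=0\ \text{ for }p>-h(x).
\end{equation}
This is a free vertex algebra in the sense of \cite{R02}. The Virasoro algebra with generators $L_n$ and central charge $c$ acts on the symbols by
\begin{equation}\label{eq:vir}
[L_n,x(p)]=\big(n(h(x)-1)-p\big)x(n+p)+\tfrac{n^3-n}{6}(\omega,x)\delta_{n+p,0}.
\end{equation}
The first family of relations in \eqref{eq:loc} is stable under all $L_n$, because $z-w$ divides $z^{n+1}-w^{n+1}$. The second is stable under $L_n$ with $n\geq-1$. So the latter operators act on $U^0$, with $L_n\one=0$. Let $U$ be the induced Virasoro module. The symbols $x(p)$ act on it according to \eqref{eq:vir}, and \eqref{eq:loc} still holds. By the existence theorem \cite[Theorem~4.5]{Kac}, $U$ is a vertex algebra with conformal vector $\omega=L_{-2}\one$. We denote by $U_k$ its weight spaces.

We treat $\omega$ as an additional symbol of weight two and degree zero, with $\omega(p)=L_p$. A {\it word} is a product $M$ of operators $x(p)$ and $L_p$, and its degree is the sum of the degrees of its letters. Let $U^{\leq d}$ be the span of the vectors $M\one$ with $\deg M\leq d$. By the Poincar\'e--Birkhoff--Witt theorem,
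\begin{equation}\label{eq:pbw}
U^{\leq d}=(U^0)^{\leq d}\oplus\sum_{p\geq2}L_{-p}U^{\leq d}.
\end{equation}

Consider a tuple $y=(x^1,\dots,x^r)$ of letters of weights $h_1,\dots,h_r$. For $S\subseteq\{1,\dots,r\}$ put
$$\Phi_S=\prod_{i\in S}x^i(z_i)\one,\qquad\Psi_S=\iota\Phi_S,$$
and denote by $\Phi_{S,k}$ and $\Psi_{S,k}$ the components of weight $k$. If $S$ is the whole set, we write $\Phi_{y,k}$. By locality, $\Phi_{S,k}$ is the expansion of a $U_k$-valued rational function that does not depend on the order of the factors. This function is homogeneous of degree $k-h_S$, and its product with $\prod_{i<j}(z_i-z_j)^{h_i+h_j}$ is a polynomial. It follows that each $U_k^{\leq d}$ is finite-dimensional, and that for fixed $d$ it is zero when $k$ is sufficiently negative. Relation \eqref{eq:vir} gives
\begin{equation}\label{eq:der}
\partial_S\Phi_S=L_{-1}\Phi_S,\quad K_S\Phi_S=L_1\Phi_S,\quad\partial_S\Psi_S=-L_1\Psi_S,\quad K_S\Psi_S=-L_{-1}\Psi_S.
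\end{equation}

\subsection{Invariant forms}

The following functions are the parameters of our construction.

\begin{defi}
A system of order $n$ assigns a covariant function $C_y$ of weights $h_1,\dots,h_r$ to every tuple $y$ of $r\geq2$ letters with $\deg y\leq n$, subject to the following conditions.
\begin{enumerate}[(i)]
\item $C_y$ is unchanged when the letters and the variables are permuted simultaneously.
\item $\ord_SC_y\geq2$ for every channel $S$.
\item For $a,b,b'\in X_2$ we have, whenever these functions are defined,
$$C_{(a,b)}=\frac{(a,b)}{(z_1-z_2)^4},\qquad C_{(a,b,b')}=\frac{(ab,b')}{(z_1-z_2)^2(z_1-z_3)^2(z_2-z_3)^2}.$$
\end{enumerate}
\end{defi}

Given a system, put $F_y=\sum\prod_BC_{y|B}$. Here the sum is over the partitions of $\{1,\dots,r\}$ into blocks $B$ of size at least two, and $F_\emptyset=1$. A block that lies in $S$ or in $S'$ contributes only to the term with $k=0$ of the expansion in Subsection~\ref{ss:cov}. A block that meets both sets has order at least two. Hence
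\begin{equation}\label{eq:cluster}
(F_y)^S_0=F_{y|S}F_{y|S'},\qquad(F_y)^S_k=0\ \text{ for }k<0\text{ and }k=1.
\end{equation}
In particular, the pole of $F_y$ on $z_i=z_j$ has order at most $h_i+h_j$.

Let $M\mapsto M^\dagger$ reverse the order of the factors in a word and replace each $x(p)$ by $(-1)^{h(x)}x(-p)$ and each $L_p$ by $L_{-p}$. Thus $x(z)^\dagger=(-z^{-2})^{h(x)}x(1/z)$.

\begin{lem}\label{l:form}
A system of order $n$ defines a symmetric bilinear pairing $(u,w)$ for $u\in U^{\leq d}$ and $w\in U^{\leq d'}$, where $d+d'\leq n$. It satisfies $(\one,\one)=1$, $(Mu,w)=(u,M^\dagger w)$ when the total degree is at most $n$, and
$$(F_y)^S_k=(\Psi_{S',k},\Phi_{S,k}).$$
Different weight spaces are orthogonal. If $n\geq2$ then $U_2^{\leq1}=A$, and the pairing on it is the given form.
\end{lem}
\begin{proof}
Define $\lambda(x^1(z_1)\cdots x^r(z_r)\one)$ to be the expansion of $F_y$ in the domain $|z_1|>\dots>|z_r|$. The symmetry of $F_y$ and the bound on its poles show that $\lambda$ respects \eqref{eq:loc}. So $\lambda$ is a functional on $(U^0)^{\leq n}$. Extend it by zero to the second summand in \eqref{eq:pbw}.

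By covariance, $\lambda$ vanishes on $L_j(U^0)^{\leq n}$ for $j=-1,0,1$. The Virasoro relations then imply that it vanishes on $L_jU^{\leq n}$, first for $j=-1,0$ and then for $j=1$. Hence the rational functions $\lambda(x^1(z_1)\cdots x^r(z_r)\one)$ are covariant even when some $x^i$ equal $\omega$. Their invariance under $\iota$ means that $\lambda(M^\dagger\one)=\lambda(M\one)$.

Put $(M\one,N\one)=\lambda(M^\dagger N\one)$. This expression is symmetric and depends on $N$ only through $N\one$, so it is well defined. The stated identities are immediate, and the weight spaces are orthogonal because $L_0^\dagger=L_0$. The last assertion follows from \eqref{eq:pbw}, \eqref{eq:vir}, and the formula for $C_{(a,b)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:3}

We construct a system of infinite order whose form has finite rank in every weight. Throughout this section a scale is given, and all letters satisfy $\deg x\leq D_{h(x)}$.

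\subsection{Flat systems}

Consider a system of order $n$ and a weight $k$ with $2D_k\leq n$. Let $R_k$ be the radical of the form on $U_k^{\leq D_k}$. Fix a complement $B_k$ to $R_k$ in this space. For $u\in U_k^{\leq n-D_k}$ define $\pi_ku\in B_k$ by the condition that $(\pi_ku,b)=(u,b)$ for all $b\in B_k$. Observe that $R_k=0$ for $k\leq2$, since $U_k^{\leq D_k}$ is $\C\one$ for $k=0$, is $A$ for $k=2$, and is zero for the other $k\leq2$.

\begin{defi}
The system is flat in weight $k$ if
\begin{equation}\label{eq:flat}
(u,w)=(\pi_ku,\pi_kw)\quad\text{for }u\in U_k^{\leq d},\ w\in U_k^{\leq d'}
\end{equation}
whenever $d,d'\geq D_k$ and $d+d'\leq n$. It is flat if it is flat in every weight.
\end{defi}

The condition is empty if $2D_k>n$. The right-hand side of \eqref{eq:flat} always equals both $(\pi_ku,w)$ and $(u,\pi_kw)$.

An {\it extension} of a system of order $n$ is a system of order at least $n$ that contains all the given letters and functions, and whose new letters, if any, have degree greater than $n$. An extension does not change the spaces $U^{\leq d}$ with $d\leq n$ or the values of the form already defined. So we keep the same $B_k$ and $\pi_k$.

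Suppose now that a flat system of order $n-1$ is given. If $d,d'>D_k$ and $d+d'=n$, then the form on $U_k^{\leq d}\times U_k^{\leq d'}$ is not yet defined, but its desired value
$$[u,w]=(\pi_ku,\pi_kw)$$
is defined. For a tuple $y$ of degree $n$, a channel $S$, and $k\leq k(S)$ as in \eqref{eq:kS}, put
$$G^S_k=[\Psi_{S',k},\Phi_{S,k}].$$
We are looking for a function $C_y$ such that
\begin{equation}\label{eq:star}
(F_y)^S_k=G^S_k\quad\text{for all channels }S\text{ and all }k\leq k(S).
\end{equation}
Since $\iota G^S_k=G^{S'}_k$, it does not matter which part of the channel is used.

\begin{prop}\label{p:ext}
A flat system of order $n-1$ has an extension of order $n$, with the same alphabet, that satisfies \eqref{eq:star} for all tuples of degree $n$. The functions $C_y$ can be chosen independently for tuples that are not permutations of each other. In every such extension, \eqref{eq:flat} holds whenever $d,d'>D_k$ and $d+d'=n$.
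\end{prop}

We divide the proof into three lemmas. The first one evaluates the same value of the form in two ways.

\begin{lem}\label{l:twoways}
Let $M$ be a word of degree $s$ that maps $U_j$ to $U_k$. Let $u\in U_j^{\leq d}$ and $w\in U_k^{\leq d'}$, where $d+s+d'=n$. If $d$ and $s+d'$ exceed $D_j$, and $d+s$ and $d'$ exceed $D_k$, then $[Mu,w]=[u,M^\dagger w]$.
\end{lem}
\begin{proof}
We have $[Mu,w]=(Mu,\pi_kw)=(u,M^\dagger\pi_kw)$. The vector $M^\dagger\pi_kw$ has degree at most $s+D_k$, and $d+\max(s+D_k,D_j)<n$. So flatness in weight $j$ gives
$$[Mu,w]=(\pi_ju,M^\dagger\pi_kw)=(M\pi_ju,\pi_kw).$$
Interchanging the roles of $u$ and $w$, we get the same value for $[u,M^\dagger w]$.
\end{proof}

\begin{lem}\label{l:exist}
For every tuple $y$ of degree $n$ with at least two letters, there is a covariant function $C_y$ that has order at least two in all channels and satisfies \eqref{eq:star}. It can be chosen to be invariant under the permutations that fix $y$.
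\end{lem}
\begin{proof}
If $y$ has at most three letters then there are no channels and any $C_y$ is suitable. So assume that $r\geq4$. We follow the sequence of vectors $m$ from Lemma~\ref{l:vanish}. For each of them we find $C_y$ such that $F=F_y$ satisfies
\begin{equation}\label{eq:ind}
F^T_j=G^T_j\quad\text{for all channels }T\text{ and all }j\leq m_T.
\end{equation}
For $m=(1,\dots,1)$ take $C_y=0$. Then \eqref{eq:ind} follows from \eqref{eq:cluster}, since $\pi_0u=(u,\one)\one$ and $\pi_j=0$ for the other $j\leq1$.

Suppose that \eqref{eq:ind} holds and that the next vector increases $m_S$ to $k$. We verify the conditions of Lemma~\ref{l:lift} for $E=F^S_k-G^S_k$. The conditions on poles and homogeneity are clear. By \eqref{eq:der} and Lemma~\ref{l:twoways},
\begin{align*}
\partial_SG^S_k&=[\Psi_{S',k},L_{-1}\Phi_{S,k-1}]=[L_1\Psi_{S',k},\Phi_{S,k-1}]=-\partial_{S'}G^S_{k-1},\\
K_{S'}G^S_k&=-[L_{-1}\Psi_{S',k-1},\Phi_{S,k}]=-[\Psi_{S',k-1},L_1\Phi_{S,k}]=-K_SG^S_{k-1}.
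\end{align*}
Compare this with \eqref{eq:sl2}. Since $F^S_{k-1}=G^S_{k-1}$, we obtain $\partial_SE=K_{S'}E=0$.

Now take a channel $T\subsetneq S$ and $j\leq m_T$. Expand all functions as iterated Laurent series in which the variables of $T$ are the smallest, those of $S\setminus T$ come next, and those of $S'$ are the largest. Consider the terms of degree $j-h_T$ in $z_T$ and of degree $k-h_S$ in $z_S$. Let $M(z)$ be the part of $\prod_{i\in S\setminus T}x^i(z_i)$ that maps $U_j$ to $U_k$.

The terms in question of $F^S_k$ are those of $F^T_j=G^T_j$, so their sum is
$$[M(z)^\dagger\Psi_{S',k},\Phi_{T,j}].$$
The corresponding terms of $G^S_k$ sum to $[\Psi_{S',k},M(z)\Phi_{T,j}]$. Since $j\leq k(T)$ and $k\leq k(S)$, Lemma~\ref{l:twoways} applies and shows that the two sums are equal. Thus $\ord_TE>m_T$. The case $T\subsetneq S'$ follows by inversion.

By Lemmas~\ref{l:lift} and~\ref{l:vanish}, $E=P^S_k$ for some $P\in H^0(\cL(m))$. Replace $C_y$ by $C_y-P$. This preserves \eqref{eq:ind} and the condition on the order of $C_y$, and it gives $F^S_k=G^S_k$.

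At the end of the sequence we have \eqref{eq:star}. All conditions on $C_y$ are affine and invariant under the permutations that fix $y$. So we may average over these permutations.
\end{proof}

\begin{lem}\label{l:interior}
If an extension of order $n$ satisfies \eqref{eq:star}, then $(u,w)=[u,w]$ for $u\in U_k^{\leq d}$ and $w\in U_k^{\leq d'}$ whenever $d,d'>D_k$ and $d+d'=n$.
\end{lem}
\begin{proof}
We use induction on $k$, which is possible because the weights in $U^{\leq n}$ are bounded below. By \eqref{eq:pbw}, it suffices to consider three kinds of vectors $u$, and similarly for $w$.

If $u\in U_k^{\leq d-1}$ then the equality follows from flatness in order $n-1$. If $u=L_{-p}u'$ with $p\geq2$ and $u'\in U_{k-p}^{\leq d}$, then the induction hypothesis and Lemma~\ref{l:twoways} give
$$(u,w)=(u',L_pw)=[u',L_pw]=[u,w].$$

So we may assume that $u$ and $w$ are coefficients of $\Phi_{S,k}$ and $\Psi_{S',k}$ for a tuple with $d_S=d$ and $d_{S'}=d'$. If $S$ consists of one letter $x$, then $D_{h(x)}\geq d>D_k$. Hence $h(x)>k$ and $\Phi_{S,k}=0$. The same applies to $S'$. Otherwise $S$ is a channel with $k\leq k(S)$, and the equality follows from \eqref{eq:star} and Lemma~\ref{l:form}.
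\end{proof}

Proposition~\ref{p:ext} follows from Lemmas~\ref{l:exist} and~\ref{l:interior}.

\subsection{Saturation}

Proposition~\ref{p:ext} does not cover the case $d=D_k$ of \eqref{eq:flat}. In that case we need to know that an element of $R_k$ stays orthogonal to all vectors that appear later.

\begin{defi}
A system of order at least $2D_k$ is saturated in weight $k$ if the following holds. In every extension, say of order $n$, that is flat in all weights less than $k$, the space $R_k$ is orthogonal to $U_k^{\leq n-D_k}$.
\end{defi}

This property passes to extensions, and it is automatic for $k\leq2$.

\begin{lem}\label{l:step}
Suppose that a system of order $n-1$ is flat and is saturated in every weight $k$ with $2D_k\leq n-1$. Then each extension as in Proposition~\ref{p:ext} is flat.
\end{lem}
\begin{proof}
We use induction on the weight $k$. By Proposition~\ref{p:ext} and symmetry, it remains to check \eqref{eq:flat} for $d=D_k$ and $d'=n-D_k\geq D_k$. In this case $u-\pi_ku\in R_k$. This vector is orthogonal to $w$ by the definition of $R_k$ if $d'=D_k$, and by saturation otherwise.
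\end{proof}

\begin{prop}\label{p:sat}
There are a scale with all terms finite and systems $\cC_2,\cC_3,\dots$, each extending the previous one, with the following property. For the scale $(\dots,D_k,\infty,\infty,\dots)$, the system $\cC_k$ is flat and is saturated in all weights at most $k$. The order of $\cC_2$ is three, and the order of $\cC_k$ is $2D_k$ for $k\geq3$.
\end{prop}
\begin{proof}
Let $\cC_2$ be the unique system of order three with alphabet $X_2$. Its tuples have no channels. So it is flat by Lemma~\ref{l:step}, applied three times starting from order zero.

Suppose that $k\geq3$ and that $\cC_{k-1}$ has been constructed. At this moment $D_j=\infty$ for $j\geq k$. When we later make one of these terms finite, the class of extensions can only shrink, so saturation in smaller weights is preserved.

{\it Step 1: the choice of $D_k$.} Consider an extension $\cC'$ of $\cC_{k-1}$, of some order $n'$, that is flat in all weights less than $k$. Put
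$$Z(\cC')=\big\{(\pi_{k-p}L_pw)_{p\geq1}\ \big|\ w\in U_k^{\leq n'-D_{k-1}}\big\}\subseteq\bigoplus_{j<k}B_j .$$
The space on the right is finite-dimensional and does not depend on $\cC'$. Choose $\cC'$ so that $\dim Z(\cC')$ is maximal. Then $Z$ is the same for every extension of $\cC'$ that is flat in weights less than $k$.

Discarding unused letters, we may assume that all letters in the alphabet $X'$ of $\cC'$ have degree at most $n'$. Choose an integer $D_k>n'$ with $D_k\geq10^5D_{k-1}$. For $0\leq d\leq D_k$ let $Q_d$ be the space $U_k^{\leq d}$ for the alphabet $X'$, and put $Q=Q_{D_k}$.

{\it Step 2: new letters.} For $1\leq d\leq D_k$ let $\mathcal{H}_d$ be the space of families $\eta=(\eta_y)$ of the following kind. The index $y=(x^1,\dots,x^r)$ runs over the tuples of degree $d$ in $X'$. Each $\eta_y(z_0,z_1,\dots,z_r)$ is covariant of weights $k,h_1,\dots,h_r$, and the family is symmetric in the letters of $y$. Finally, for all $T\subsetneq\{1,\dots,r\}$ with $|T|\geq2$ we require that
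$$\ord_T\eta_y>\max\{j\mid D_j<d_T\}.$$
The space $\mathcal{H}_d$ is finite-dimensional.

Choose a basis in each $\mathcal{H}_d$. For every basis element $\eta\in\mathcal{H}_d$ adjoin a letter $x_\eta$ of weight $k$ and degree $D_k$. Let $W$ be the span of the vectors $x_\eta(-k)\one$. Then $U_k^{\leq D_k}=Q\oplus W$, and $L_pW=0$ for $p\geq1$.

We raise the order to $2D_k$ by Proposition~\ref{p:ext} and Lemma~\ref{l:step}, making the following particular choices. For $\eta\in\mathcal{H}_d$ and a tuple $y$ in $X'$ we put
$$C_{(x_\eta,y)}=0\ \text{ if }\deg y<d,\qquad C_{(x_\eta,y)}=\eta_y\ \text{ if }\deg y=d.$$
Let us check \eqref{eq:star} for these tuples. For them $F=C$. Take a channel $T$ not containing the letter $x_\eta$. Then $k(T)=\max\{j\mid D_j<d_T\}$, so $F^T_j=0$ for $j\leq k(T)$. On the other hand, $G^T_j=(\Psi_{T',j},\pi_j\Phi_{T,j})$, and $\pi_j\Phi_{T,j}$ has degree less than $d_T$. By \eqref{eq:vir}, $G^T_j$ is expressed through functions $F_{(x_\eta,y')}$ with $\deg y'<d$. These are all zero, as required.

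The functions $C_{(x_\eta,x_{\eta'})}$ have degree $2D_k$ and no channels. They can be chosen to give any symmetric form on $W$. We use this freedom to achieve that
\begin{equation}\label{eq:RQ}
R_k\subseteq Q.
\end{equation}
Let $N$ be the orthogonal complement of $Q$ in $Q\oplus W$. It does not depend on the form on $W$. The form on $N$ descends to $N/(N\cap Q)$, which we identify with a subspace of $W$. There it is the sum of a fixed form and the restriction of the form on $W$. Choose the latter so that the sum is non-degenerate. Since $R_k\subseteq N$, we get \eqref{eq:RQ}. This completes the definition of $\cC_k$.

{\it Step 3: saturation in weight $k$.} Consider an extension of $\cC_k$ of order $n$ that is flat in weights less than $k$, and take $w\in U_k^{\leq n-D_k}$. We claim that there is $b\in Q\oplus W$ such that $w-b$ is orthogonal to $Q$. By \eqref{eq:RQ}, this gives $(z,w)=(z,b)=0$ for all $z\in R_k$, which is the required property.

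By Step~1, there is $b_0\in Q$ such that $w_0=w-b_0$ satisfies $\pi_{k-p}L_pw_0=0$ for all $p\geq1$. Flatness in smaller weights implies that
\begin{equation}\label{eq:desc}
(w_0,L_{-p}U_{k-p}^{\leq D_k})=0\quad\text{for all }p\geq1.
\end{equation}
In particular, $w_0$ is orthogonal to $Q_0$. Subtracting an element of $W$ from $w_0$ preserves \eqref{eq:desc}. Suppose that such subtractions have produced a vector $w_{d-1}$ orthogonal to $Q_{d-1}$, where $1\leq d\leq D_k$.

For the tuples $y$ of degree $d$ in $X'$ consider the functions $(w_{d-1},\Phi_{y,k})$. They are translation invariant by \eqref{eq:der} and \eqref{eq:desc}. So they are the values at $z_0=\infty$ of covariant functions $\eta_y$, as in Subsection~\ref{ss:cov}. We show that $(\eta_y)\in\mathcal{H}_d$.

Take $T$ as in the definition of $\mathcal{H}_d$ and $j$ with $D_j<d_T$. Then $j<k$. The coefficients of the $j$-th term in the expansion for $T$ have the form $(w_{d-1},Mu)$, where $u\in U_j^{\leq d_T}$ and $M$ is a word of degree $d-d_T$. By flatness in weight $j$,
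$$(w_{d-1},Mu)=(M^\dagger w_{d-1},u)=(M^\dagger w_{d-1},\pi_ju)=(w_{d-1},M\pi_ju).$$
This is zero, because $M\pi_ju\in Q_{d-1}$. Thus $(\eta_y)\in\mathcal{H}_d$.

By Step~2, there is $\xi\in W$ that is orthogonal to $Q_{d-1}$ and satisfies $(\xi,\Phi_{y,k})=(w_{d-1},\Phi_{y,k})$ for all $y$ of degree $d$. By \eqref{eq:pbw} and \eqref{eq:desc}, the vector $w_d=w_{d-1}-\xi$ is orthogonal to $Q_d$. For $d=D_k$ we obtain the claim.
\end{proof}

\subsection{The factor algebra}

Take the union of the systems $\cC_k$ from Proposition~\ref{p:sat}, and let $U$ be the union of the corresponding vertex algebras. The form is now defined on all of $U$, and \eqref{eq:flat} holds in every weight with no restriction on the degrees.

The radical $U^\perp$ is graded and invariant under all words. Since the letters and $\omega$ generate $U$, it is an ideal. Put $V=U/U^\perp$. By \eqref{eq:flat}, we have $u-\pi_ku\in U^\perp$ for all $u\in U_k$. The form is non-degenerate on $B_k$, so $V_k\cong B_k$. Hence all $V_k$ are finite-dimensional, $V_0=\C\one$, $V_2=A$, and $V_k=0$ for $k<0$ and $k=1$. Therefore, $V$ is a vertex operator algebra of moonshine type with conformal vector $\omega=2e$ and central charge $c=8(e,e)$.

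A non-zero ideal of $V$ is graded, so it contains a non-zero homogeneous vector $u$. There is a word $M$ with $(M\one,u)\neq0$. Then $M^\dagger u$ is a non-zero multiple of $\one$. Thus $V$ is simple.

By Lemma~\ref{l:form}, the form on $V_2$ is the given form on $A$. It remains to compare the symmetric trilinear forms $(a_{(1)}b,b')$ and $(ab,b')$. They agree for $a,b,b'\in X_2$ by the formula for $C_{(a,b,b')}$. They also agree for $a=\omega$, since $\omega_{(1)}b=2b=\omega b$. Hence they coincide, and the Griess algebra of $V$ is $A$.

Finally, we may replace $V$ by the subalgebra generated by $V_2$, factored by the radical of the restricted form. This does not change $V_2$, and the result is simple by the same argument. Theorem~\ref{thm:1} is proved.

\section{Jordan and Matsuo algebras}\label{sec:4}

In this section we prove Theorem~\ref{thm:2}. In each case it suffices to exhibit an identity and a suitable form.

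A finite-dimensional simple Jordan algebra has an identity $e$. The trace of multiplication by $xy$ defines a non-degenerate Frobenius form $(x,y)$ on it \cite{Ja68}, and $(e,e)$ equals the dimension of the algebra. After rescaling the form, $8(e,e)$ is any prescribed non-zero number. So claim $(i)$ follows from Theorem~\ref{thm:1}.

Let $(G,D)$ be a finite connected 3-transposition group and let $\eta\neq0,1$. The Matsuo algebra $M_\eta(G,D)$ has basis $D$. Its product is given by $aa=a$, by $ab=0$ if $a$ and $b$ are distinct and commute in $G$, and by $ab=\frac\eta2(a+b-a^b)$ otherwise. It has a Frobenius form with Gram matrix $I+\frac\eta2\Gamma$, where $\Gamma$ is the adjacency matrix of the non-commuting graph \cite{HRS}. By hypothesis, this form is non-degenerate.

The graph is regular, say of valency $v$. Since $v$ is an eigenvalue of $\Gamma$, the number $t=1+\eta v/2$ is non-zero. The multiplication rules give $(\sum_{b\in D}b)a=ta$ for all $a\in D$. Thus $e=t^{-1}\sum_{b\in D}b$ is an identity, and $(e,e)=|D|/t\neq0$. Rescaling the form as before, we obtain claim $(ii)$.

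For claim $(iii)$, adjoin an identity to the given algebra and denote the result by $B$. Let $B$ act on the dual space $B^*$ by $(bf)(x)=f(bx)$. Define a product and a form on $A=B\oplus B^*$ by
$$(b+f)(b'+f')=bb'+bf'+b'f,\qquad(b+f,b'+f')=f(b')+f'(b).$$
The identity of $B$ is an identity of $A$, and the form is non-degenerate. It is Frobenius because the expression
$$\big((b+f)(b'+f'),\,b''+f''\big)=f(b'b'')+f'(bb'')+f''(bb')$$
is symmetric in its three arguments. Now Theorem~\ref{thm:1} applies to $A$, and the proof is complete.

\end{document}
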